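\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\symm}{\mathfrak{S}}
\newcommand{\Park}{\mathsf{Park}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Krew}{\mathsf{Krew}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\mult}{\mathrm{mult}}

\title[Rational Noncrossing Partitions for Reflection Groups]{Rational Noncrossing Partitions and Parking Functions for Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

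\begin{abstract}
Bodnar (2017) constructed rational noncrossing partitions and parking functions for the symmetric group $\symm_a$ at every parameter $b$ coprime to $a$, and proved cyclic sieving and a character formula for a rotation of order $b-1$. We extend these theorems to all irreducible real reflection groups by a uniform geometric construction. At the Fuss parameters we identify the construction with noncrossing parking functions, for every well-generated complex reflection group. This proves the Intermediate and Generic Strong Conjectures of Armstrong, Reiner and Rhoades and of Rhoades in all types. We also show that their Strong Conjecture is false. Finally, we describe the rational objects by factorizations of a Coxeter element in all classical types, and in every type when the parameter is $\pm1$ modulo the Coxeter number.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be an irreducible real reflection group of rank $n$, acting on a complex vector space $V$, with degrees $d_1\le\dots\le d_n=h$. If $W$ is a Weyl group with root lattice $Q$ and $p$ is coprime to $h$, then by a theorem of Haiman \cite{Haiman} the group $W$ has
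\[
\Cat(W,p)=\prod_{i=1}^n\frac{p+d_i-1}{d_i}
\]
orbits on $Q/pQ$. Two families of noncrossing objects of this cardinality are known to carry a rotation of order $p-1$.

The first family has $W=\symm_a$ and $p=b$. For $a<b$ it was defined by Armstrong, Rhoades and Williams \cite{ARW}, and its rotation was studied by Bodnar and Rhoades \cite{BR}. Bodnar \cite{Bodnar} treated all coprime pairs. She proved cyclic sieving, computed the character of $\symm_a\times\Z_{b-1}$ on the associated parking functions, and asked for a uniform extension to other reflection groups.

The second family has $W$ arbitrary and $p=kh+1$. It consists of Armstrong's $k$-divisible noncrossing partitions \cite{Armstrong}. Armstrong, Reiner and Rhoades \cite{ARR} (for $k=1$) and Rhoades \cite{Fuss} attached to it a $W\times\Z_{kh}$-set $\Park^{NC}_W(k)$. They conjectured that this set is isomorphic to the fixed point set $V^\Theta$ of a homogeneous system of parameters $\Theta$ of degree $kh+1$. The Intermediate Conjecture asserts this for some $\Theta$, the Generic Strong Conjecture for generic $\Theta$, and the Strong Conjecture for every $\Theta$. The first two are known for the infinite families, real \cite{Evidence} and complex \cite{Stack}. In the exceptional types, characters have been computed case by case \cite{ARR,DJV}, but to our knowledge the isomorphism has remained open.

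For general $W$ and $p$, objects counted by $\Cat(W,p)$ were constructed by Galashin, Lam, Trinh and Williams \cite{GLTW}, and further models were given by Defant and Williams \cite{DW}. No action of $W\times\Z_{p-1}$ is known on the corresponding parking objects. Stack and Williams \cite{SW} recently determined the degrees in which the relevant systems of parameters exist.

Call $p\ge2$ \emph{admissible} if it is coprime to $h$ and congruent modulo $h$ to an exponent $d_i-1$. For Weyl groups the second condition follows from the first. We prove four things.

\begin{enumerate}
\item For every $W$ and every admissible $p$ there is a canonical $W\times\Z_{p-1}$-set $\Park(W,p)$ in which each subgroup $H$ fixes exactly $p^{\dim V^H}$ points. Its set of $W$-orbits, $NC(W,p)$, exhibits Catalan and Kreweras cyclic sieving. In type $A$ these are Bodnar's objects, up to isomorphism.
\item For $p=kh+1$ there is an explicit $\Theta$ and an explicit equivariant bijection $V^\Theta\to\Park^{NC}_W(k)$. This holds for all well-generated complex reflection groups, and it proves the Intermediate and Generic Strong Conjectures.
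\item The sets $NC(W,p)$ and $\Park(W,p)$ can be described by factorizations of a Coxeter element for every admissible $p$ in types $A$, $B$, $D$, $I_2(m)$ and $H_3$, and for $p\equiv\pm1\pmod h$ in all types.
\item The Strong Conjecture fails in type $B_n$ for every $n\ge3$.
\end{enumerate}

Statement (3) falls short of the whole range. Sixteen residue classes of $p$ remain, in types $F_4$, $H_4$, $E_6$, $E_7$ and $E_8$. For these we have the geometric model and all of its consequences, but no description by factorizations.

The proof of (1) adapts an argument that Etingof gave for the Fuss parameters \cite[Appendix]{ARR}. The proof of (2) rests on Bessis's theory of the Lyashko--Looijenga map \cite{Bessis}. The idea of recasting the parking conjecture in that theory is due to Gordon and Ripoll, as reported in \cite{Prelim}. What we add is the system of parameters, which we obtain by lifting the vector field $u^{k+1}\partial_u$ through the Lyashko--Looijenga map. Statement (3) is deduced from (2) by a computation in a small nilpotent algebra.

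The paper proceeds as follows. \textbf{Section 2} recalls noncrossing partitions, parking loci and Bessis's theorem. \textbf{Section 3} constructs $NC(W,p)$. In \textbf{Section 4} we describe rotation in terms of periodic factorizations and settle the Fuss case. \textbf{Section 5} introduces schedules, which select the factorizations belonging to a rational parameter. \textbf{Section 6} proves cyclic sieving. \textbf{Section 7} collects the consequences for parking functions and gives the counterexample, and \textbf{Section 8} states what is left open.

\section{Background}

In this section, in Section 4 and in Section 5.1, the group $W\subset GL(V)$ may be any irreducible well-generated complex reflection group, with largest degree $h$. Elsewhere it is real unless we say otherwise.

\subsection{Noncrossing Partitions}

Let $T$ be the set of reflections and $\ell$ the word length with respect to $T$. A product $w_1\cdots w_m$ is \emph{reduced} if its length is $\sum\ell(w_j)$. We write $u\le w$ if $u\cdot(u^{-1}w)$ is reduced. Fix a Coxeter element $c$, and let $NC=\{w:w\le c\}$. This set is stable under conjugation by $c$, and it contains every factor of a reduced factorization of any of its elements. For $w\in NC$ we have $\ell(w)=\operatorname{codim}V^w$. We write $W_w$ for the pointwise stabilizer of $V^w$.

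\subsection{Parking Loci}

Let $p\ge2$ and put $N=p-1$. We realize $\Z_N$ as the group $\mu_N$ of $N$th roots of unity, so that $W\times\mu_N$ acts on $V$ by $(w,\zeta)x=\zeta wx$.

An \emph{hsop of degree $p$} is a $W$-equivariant polynomial map $\Theta:V\to V$, homogeneous of degree $p$, with $\Theta^{-1}(0)=\{0\}$. Its \emph{parking locus} is $V^\Theta=\{x:\Theta(x)=x\}$. We call $\Theta$ \emph{reduced} if $D\Theta(x)-1$ is invertible for every $x\in V^\Theta$.

\begin{defn}
A finite $W\times\mu_N$-set is a \emph{$p$-parking set} if every subgroup $H\le W\times\mu_N$ fixes exactly $p^{\dim V^H}$ of its points.
\end{defn}

By Burnside's theorem on marks, a finite $G$-set is determined by the numbers of fixed points of the subgroups of $G$. Any two $p$-parking sets are therefore isomorphic. The next lemma is close to results of Rhoades \cite{Evidence}.

\begin{lemma}\label{marks}
If $\Theta$ is a reduced hsop of degree $p$, then $V^\Theta$ is a $p$-parking set. The reduced hsops form a Zariski open subset of the space of equivariant maps of degree $p$.
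\end{lemma}

\begin{proof}
The map $\Theta$ commutes with $W\times\mu_N$, so it preserves $V^H$. It has no nontrivial zero there, so the equations $\Theta(x)=x$ on $V^H$ have no solutions at infinity. By B\'ezout's theorem they have $p^{\dim V^H}$ solutions, counted with multiplicity. Each solution is simple, because the invertible map $D\Theta(x)-1$ preserves $V^H$.

The hsops form the open set on which a resultant is nonzero. Over this set the family of fixed point schemes is finite, so the locus of degenerate fixed points has closed image.
\end{proof}

\subsection{The Lyashko--Looijenga Map}

Let $f_1,\dots,f_n$ be basic invariants, with $\deg f_n=h$. The discriminant $\Delta(f_1,\dots,f_n)$ is monic of degree $n$ in $f_n$ \cite[Theorem 2.4]{Bessis}. Let $E_n\cong\C^n$ be the space of multisets of $n$ complex numbers. Define $\Lambda:V\to E_n$ by letting $\Lambda(x)$ be the multiset of roots $u$ of
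\[
\Delta\bigl(f_1(x),\dots,f_{n-1}(x),f_n(x)+u\bigr).
\]
This map is $W$-invariant, and $\Lambda(\lambda x)=\lambda^h\Lambda(x)$.

Consider the curve $C_x=\{y\in V:f_i(y)=f_i(x)\text{ for }i<n\}$ with the function $u=f_n(y)-f_n(x)$. Over $\C\setminus\Lambda(x)$ it is a covering with group $W$. Its fiber over $u=0$ is the orbit $Wx$.

Fix $v\in V$ with $f_1(v)=\dots=f_{n-1}(v)=0$ and $f_n(v)=1$. We take for $c$ the Coxeter element with $cv=e^{2\pi i/h}v$. For $\theta\in\R$ and large $r$, the implicit function theorem gives a point $y(r,\theta)\in C_x$ over $re^{i\theta}$ that is asymptotic to $r^{1/h}e^{i\theta/h}v$. It satisfies
\begin{equation}\label{branch}
y(r,\theta+2\pi)=c\,y(r,\theta).
\end{equation}
A loop based at $re^{i\theta}$ has \emph{monodromy} $w$ if its lift starting at $y(r,\theta)$ ends at $w\,y(r,\theta)$. A \emph{distinguished system} for a multiset $U$ is a sequence of counterclockwise loops, one around each distinct point of $U$, which follow disjoint simple paths and whose product is the large counterclockwise circle.

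\begin{theorem}[{Bessis \cite[Section 5 and Theorem 7.20]{Bessis}}]\label{bessis}
\leavevmode
\begin{enumerate}
\item[(a)] The map $\Lambda$ is finite. It is \'etale over the multisets consisting of $n$ distinct nonzero points.
\item[(b)] The multiplicity of $0$ in $\Lambda(x)$ is the rank of the stabilizer of $x$ in $W$.
\item[(c)] Fix $U\in E_n$ and a distinguished system for $U$. Taking monodromies is a bijection from $\Lambda^{-1}(U)/W$ to the set of reduced factorizations $c=w_1\cdots w_m$ in which $\ell(w_j)$ is the multiplicity of the $j$th point of $U$.
\end{enumerate}
\end{theorem}

Bessis states (c) for one particular distinguished system. Any other system differs from it by Hurwitz moves, which act bijectively on factorizations. Douvropoulos \cite{Dou} gives a detailed account of the theorem, corrects the proof of finiteness, and explains that for real $W$ the theorem is now known without case analysis.

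\section{Construction and Properties of $NC(W,p)$}

Let $W$ be real and $p$ admissible. The exponent condition cannot be dropped: an hsop of degree $p$ sends $v$ to an eigenvector of $c$ with eigenvalue $e^{2\pi ip/h}$.

We regard roots $\alpha$ as linear forms on $V$, with coroots $\alpha^\vee\in V$. Comparing traces gives $\sum_{\alpha>0}\alpha(y)\alpha^\vee=hy$.

We use the following known fact \cite{DJO,FS}. If $p$ is congruent to an exponent modulo $h$, there is a nonzero equivariant map $\Theta$, homogeneous of degree $p$, whose coordinates are annihilated by the Dunkl operators with parameter $p/h$. Written out, this says that
\begin{equation}\label{dunkl}
D\Theta(x)\,y=\frac ph\sum_{\alpha>0}\frac{\alpha(\Theta(x))}{\alpha(x)}\,\alpha(y)\,\alpha^\vee .
\end{equation}
The quotients here are polynomials, by equivariance. The hsop property in the next proposition is known \cite{GG}, and the proof of reducedness follows Etingof's.

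\begin{proposition}\label{cherednik}
For admissible $p$, the map $\Theta$ is unique up to a scalar and is a reduced hsop.
\end{proposition}

\begin{proof}
Let $x\ne0$, and let $W_1,W_2,\dots$ be the irreducible factors of its stabilizer. Write $V=X\oplus\bigoplus_jV_j$, where $X$ is the fixed space of the stabilizer and $V_j$ is the reflection representation of $W_j$. Let $\pr_j$ be the projection onto $V_j$. The Coxeter number $h_j$ of $W_j$ is smaller than $h$, so $ph_j/h$ is not an integer.

Suppose that $\Theta(x)=0$, and let $\Theta_m(y)$, with $m\ge1$, be the lowest nonzero homogeneous term of $\Theta(x+y)$. Apply \eqref{dunkl} at the point $x+y$ in the direction $y$. The roots with $\alpha(x)\ne0$ contribute only in degrees above $m$, so
\[
m\,\Theta_m(y)=\frac ph\sum_jh_j\,\pr_j\Theta_m(y).
\]
This forces $m=ph_j/h$ for some $j$, which is impossible. Hence $\Theta$ is an hsop. The same argument shows that a solution of \eqref{dunkl} is determined by its value at $v$. That value lies in the $e^{2\pi ip/h}$-eigenspace of $c$, which is a line. This proves uniqueness.

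Now suppose that $\Theta(x)=x\neq0$, and put $L=D\Theta(x)$. Since $L$ commutes with the stabilizer of $x$, it acts on each $V_j$ by a scalar $\lambda_j$. The polynomial $\alpha(\Theta)/\alpha$ takes the value $\lambda_j$ at $x$ if $\alpha$ is a root of $W_j$, and the value $1$ if $\alpha(x)\ne0$. So \eqref{dunkl} reads
\[
L=p+\frac ph\sum_j(\lambda_j-1)h_j\,\pr_j .
\]
Thus $L=p$ on $X$, and $(\lambda_j-1)(1-ph_j/h)=p-1\ne0$. It follows that $L-1$ is invertible. At the origin we have $L=0$.
\end{proof}

\begin{defn}
For admissible $p$, let $\Park(W,p)=V^\Theta$, with $\Theta$ as in Proposition \ref{cherednik}, and let $NC(W,p)=\Park(W,p)/W$. \emph{Rotation} is the action of $\mu_{p-1}$. An element of $NC(W,p)$ has \emph{type} $X$, where $X$ is a flat of the reflection arrangement, if it contains a point whose stabilizer in $W$ has fixed space $X$.
\end{defn}

Rescaling $\Theta$ only dilates $V^\Theta$. By Lemma \ref{marks}, $\Park(W,p)$ is a $p$-parking set. The next two sections give combinatorial descriptions of it.

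\section{Rotation and the Fuss Case}

\subsection{Periodic Factorizations}

Let $(w_s)_{s\in\R}$ be a family in $NC$ with only finitely many nonidentity terms in each bounded interval. We write $w_{(s,s']}$ for the product of the terms indexed by $(s,s']$, taken in increasing order.

\begin{defn}
Such a family is a \emph{periodic factorization} if $w_{s+1/h}=c^{-1}w_sc$ for all $s$, and each product $w_{(s,s+1/h]}$ is reduced and lies in $NC$. In that case we define $\pi_s\in NC$ by
\[
c=\pi_s\,w_{(s,s+1/h]}.
\]
A \emph{labeling} is a family of cosets $K_s\in W/W_{\pi_s}$ with $K_{s'}=K_s\,w_{(s,s']}$ for $s<s'$. Let $\PP$ be the set of labeled periodic factorizations.
\end{defn}

A factorization $c=\pi\cdot w\cdot u$ is reduced if and only if $c=(w^{-1}\pi w)\cdot u\cdot(c^{-1}wc)$ is. So the condition on products need only be checked for one $s$, and $\pi_{s'}=w_{(s,s']}^{-1}\,\pi_s\,w_{(s,s']}$. In particular, each coset of $W_{\pi_0}$ extends to a unique labeling.

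The group $W$ acts on $\PP$ by multiplying the cosets on the left. We have $K_{s+1/h}=K_s\pi_s^{-1}c=K_sc$, so translation by $1$ fixes every element of $\PP$. The unit circle $S^1$ therefore acts on $\PP$, with $e^{2\pi it}$ sending $(w_s,K_s)_s$ to $(w_{s+t},K_{s+t})_s$. The two actions commute.

Let $\PP_k\subset\PP$ consist of the elements with $w_s=1$ for all $s\notin\frac1{kh}\Z$. An element of $\PP_k$ amounts to a reduced factorization $c=u_0u_1\cdots u_k$, where $u_0=\pi_0$ and $u_j=w_{j/kh}$ for $j\ge 1$, together with a coset $K\in W/W_{u_0}$. Put $u=cu_kc^{-1}$. Translation by $-1/kh$ is the map
\[
(u_0,u_1,\dots,u_k;\,K)\longmapsto(uu_0u^{-1},u,u_1,\dots,u_{k-1};\,Ku^{-1}).
\]
These are the data and the generator used in \cite{Fuss,Evidence}. Thus $\PP_k$ is the $W\times\Z_{kh}$-set $\Park^{NC}_W(k)$. For real $W$ the choice between this generator and its inverse does not matter, since complex conjugation shows that the numbers $\dim V^H$ are unaffected by it.

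\begin{proposition}\label{realize}
There is a $W\times S^1$-equivariant bijection
\[
\{x\in V:\Lambda(x)\subset\{0\}\cup S^1\}\longrightarrow\PP .
\]
It carries $\{x:\Lambda(x)\subset\{0\}\cup\mu_k\}$ onto $\PP_k$.
\end{proposition}

\begin{proof}
Let $x$ lie in the left side. For $s\in\R$, put $\theta=-2\pi hs$ and consider the ray of argument $\theta$, with the branch $y(r,\theta)$ over its far end. Let $w_s$ be the monodromy of the loop that comes in along the ray, circles $e^{i\theta}$ counterclockwise, and returns. Thus $w_s=1$ unless $e^{i\theta}\in\Lambda(x)$. Equation \eqref{branch} gives $w_{s+1/h}=c^{-1}w_sc$.

Next, continue the branch along the ray to $u=0$, passing $e^{i\theta}$ on the side of larger $s$. Call the endpoint $y_s\in Wx$, and let $\pi_s$ be the monodromy around $0$ along this path. By the definition of monodromy,
\[
y_s=w_{(s,s']}\,y_{s'}\qquad(s<s').
\]
The loop around $0$, followed by the loops around the nonzero points of $\Lambda(x)$ in clockwise order starting from this ray, is a distinguished system. (The first loop is omitted if $0\notin\Lambda(x)$, in which case $\pi_s=1$.) By Theorem \ref{bessis}(c), $c=\pi_sw_{(s,s+1/h]}$ is a reduced factorization. So $(w_s)$ is a periodic factorization. The same theorem shows that $Wx\mapsto(w_s)$ is a bijection from orbits to periodic factorizations, because the positions and lengths of the $w_s$ record $\Lambda(x)$.

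The stabilizer of $y_s$ contains $\pi_s$, and it has rank $\ell(\pi_s)=\operatorname{codim}V^{\pi_s}$ by Theorem \ref{bessis}(b). Being parabolic, it equals $W_{\pi_s}$. Hence
\[
K_s=\{a\in W:a\,y_s=x\}
\]
is a labeling, and the points of the orbit $Wx$ correspond bijectively to the labelings.

Replacing $x$ by $ax$ with $a\in W$ leaves $C_x$ and $y_s$ unchanged and replaces $K_s$ by $aK_s$. If $\lambda=e^{2\pi it}$, then $C_{\lambda x}=\lambda C_x$, and the branch of $C_{\lambda x}$ at $\theta$ is $\lambda$ times the branch of $C_x$ at $\theta-2\pi ht$. So the data of $\lambda x$ at $s$ are the data of $x$ at $s+t$. Finally, $e^{-2\pi ihs}\in\mu_k$ exactly when $s\in\frac1{kh}\Z$.
\end{proof}

\subsection{A Lifted Vector Field}

For $k\ge0$, the symmetric vector field $\sum_iu_i^{k+1}\partial/\partial u_i$ descends to a polynomial vector field $\eta_k$ on $E_n$. Its local flow moves each point of a multiset along the flow of $u^{k+1}\partial_u$. We identify vector fields on $V$ with maps $V\to V$, and we say that $\xi$ \emph{lifts} $\eta$ if $D\Lambda(x)\,\xi(x)=\eta(\Lambda(x))$ for all $x$. The next lemma uses the classical principle that a vector field tangent to a branch divisor lifts to the cover.

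\begin{lemma}\label{lift}
The field $h\eta_k$ has a unique holomorphic lift $\Theta_k$. It is a $W$-equivariant polynomial map, homogeneous of degree $kh+1$, and $\Theta_0=\id$.
\end{lemma}

\begin{proof}
Let $D\subset E_n$ be the hypersurface of multisets that contain $0$ or a repeated point. The flow of $\eta_k$ preserves $D$, so $\eta_k$ is tangent to $D$. By Theorem \ref{bessis}(a), there is a unique lift on $V\setminus\Lambda^{-1}(D)$.

Since $\Lambda$ is finite, the preimage of the singular locus of $D$ has codimension at least two. Near any other point of $\Lambda^{-1}(D)$ there are coordinates in which
\[
\Lambda(z_1,\dots,z_n)=(z_1^m,z_2,\dots,z_n)=(t_1,\dots,t_n),\qquad D=\{t_1=0\}.
\]
A field tangent to $D$ has the form $a_1t_1\partial_{t_1}+\sum_{i>1}a_i\partial_{t_i}$. It lifts to $\frac1ma_1z_1\partial_{z_1}+\sum_{i>1}a_i\partial_{z_i}$, which is holomorphic. By Hartogs's theorem, the lift extends to all of $V$.

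Uniqueness of the lift gives equivariance. Together with $\Lambda(\lambda x)=\lambda^h\Lambda(x)$, it also gives $\Theta_k(\lambda x)=\lambda^{kh+1}\Theta_k(x)$ and $\Theta_0=\id$. A homogeneous holomorphic map is a polynomial.
\end{proof}

\begin{theorem}\label{fuss}
Let $W$ be an irreducible well-generated complex reflection group and $k\ge1$. Then $\Theta_k$ is a reduced hsop of degree $kh+1$, and
\[
V^{\Theta_k}=\{x\in V:\Lambda(x)\subset\{0\}\cup\mu_k\}.
\]
Consequently $V^{\Theta_k}\cong\Park^{NC}_W(k)$ as $W\times\mu_{kh}$-sets, and $\Park^{NC}_W(k)$ is a $(kh+1)$-parking set.
\end{theorem}

\begin{proof}
Suppose that $\xi$ lifts $\eta$. Then $\Lambda$ maps integral curves of $\xi$ to integral curves of $\eta$. The fibers of $\Lambda$ are finite, so $\xi(x)=0$ if and only if $\eta(\Lambda(x))=0$.

The field $\eta_k$ vanishes only at the multiset $\{0,\dots,0\}$. Its preimage is a finite cone, hence $\{0\}$, and so $\Theta_k$ is an hsop. The field $\xi=(\Theta_k-\id)/h$ lifts $\eta_k-\eta_0$, which vanishes exactly at the multisets supported on the zeros of $u^{k+1}-u$. This gives the description of $V^{\Theta_k}$.

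It remains to prove that $L=D\xi(x)$ is invertible at each zero $x$ of $\xi$. The derivative of $u^{k+1}-u$ is $-1$ at $0$ and $k$ at each point of $\mu_k$. A holomorphic vector field in one variable is linearizable at a simple zero. So near each of its zeros, the flow of $i(u^{k+1}-u)\partial_u$ at time $2\pi$ is the identity.

Let $\varphi_t$ be the flow of $i\xi$ near $x$. Then $\Lambda\circ\varphi_{2\pi}=\Lambda$ near $x$. Since $\Lambda$ is finite, the automorphisms of the germ $(V,x)$ that preserve $\Lambda$ form a finite group. Hence $\varphi_{\omega}=\id$ near $x$, for some $\omega>0$. Define
\[
\psi(y)=\frac1\omega\int_0^\omega e^{-itL}\bigl(\varphi_t(y)-x\bigr)\,dt .
\]
Then $D\psi(x)=\id$. The integrand has period $\omega$, so $\psi\circ\varphi_t=e^{itL}\psi$. In the coordinates $\psi$, the field $\xi$ is therefore the linear field $L$, and its zero set near $x$ is $\ker L$. This zero set is finite, so $\ker L=0$.

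The last sentence of the theorem follows from Proposition \ref{realize} and Lemma \ref{marks}.
\end{proof}

\section{Schedules}

\subsection{Counting Invariant Factorizations}

In the Fuss case, any element of $NC$ may occur at a position in $\frac1{kh}\Z$. For other parameters we prescribe which elements may occur at which positions. Recall that $N=p-1$.

\begin{defn}
A \emph{$p$-schedule} is a family $S=(S_s)_{s\in\R}$ of subsets of $NC$, each containing $1$, with $S_s=\{1\}$ for all but finitely many $s\in[0,1]$, such that the following hold.
\begin{enumerate}
\item[(S1)] For all $s$, we have $S_{s+1/N}=S_s$ and $S_{s+1/h}=c^{-1}S_sc$.
\item[(S2)] Every $w\in NC$ has exactly one reduced factorization $w=\prod_{0<s\le1/N}w_s$, taken in increasing order, with $w_s\in S_s$.
\end{enumerate}
Let $\PP(S)\subset\PP$ consist of the elements with $w_s\in S_s$ for all $s$.
\end{defn}

The set $\PP(S)$ is finite, and by (S1) it is stable under $W\times\mu_N$. Its $W$-orbits are the reduced factorizations
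\[
c=\pi_0\prod_{0<s\le1/h}w_s,\qquad w_s\in S_s,
\]
and rotation is translation by $1/N$. If $N=kh$, we obtain a schedule with $\PP(S)=\PP_k$ by taking $S_s=NC$ for $s\in\frac1N\Z$ and $S_s=\{1\}$ otherwise.

\begin{theorem}\label{schedule}
If $S$ is a $p$-schedule, then $\PP(S)$ is a $p$-parking set.
\end{theorem}

\begin{proof}
Fix $H\le W\times\mu_N$, and let $\mu_d$ be its image in $\mu_N$. We will show that $|\PP(S)^H|$ is the value at $N$ of a polynomial that depends only on $H$. The Fuss case will then identify the polynomial.

\textbf{Step 1: Invariant families.} Let $e=\gcd(d,h)$ and $\delta=e/dh$, and choose integers $x,y$ with $\delta=x/d+y/h$. Let $NC'$ be the set of elements of $NC$ that commute with $c^{h/e}$, and put $\sigma(w)=c^{-y}wc^y$. We claim that a family $(w_s)$ in $NC$ satisfies
\[
w_{s+1/d}=w_s\quad\text{and}\quad w_{s+1/h}=c^{-1}w_sc
\]
if and only if it lies in $NC'$ and satisfies $w_{s+\delta}=\sigma(w_s)$. The forward direction holds because $1/e$ is an integer multiple of both $1/d$ and $1/h$. The converse holds because $1/d=(h/e)\delta$, $1/h=(d/e)\delta$ and $yd/e\equiv1\pmod{h/e}$.

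Such a family is determined by its terms in $(0,\delta]$. Let $u=w_{(0,\delta]}$. The family is a periodic factorization exactly when this product is reduced and $u\,\sigma(u)\cdots\sigma^{d/e-1}(u)$ is a reduced product in $NC$. A labeling is fixed by $(a,e^{2\pi ij/d})$, where $j\ge0$, exactly when $aK_0w_{(0,j/d]}=K_0$. Both $\pi_0$ and $w_{(0,j/d]}$ depend only on $u$. So the number of $H$-fixed labelings depends only on $u$. Call this number $\lambda(u)$, and set $\lambda(u)=0$ if $u\in NC'$ does not arise from a periodic factorization.

\textbf{Step 2: A twisted trace.} Let $A$ be the $\Q$-algebra with basis $NC'$, in which the product of two basis elements is their product in $W$ if that is reduced and lies in $NC$, and is zero otherwise. This algebra is associative and graded by $\ell$. Its elements of positive degree are nilpotent, and $\sigma$ is an automorphism with $\sigma^h=\id$. Extend $\lambda$ linearly to $A$. We claim that
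\begin{equation}\label{trace}
\lambda(uu')=\lambda(u'\sigma(u))\qquad(u,u'\in A).
\end{equation}
For $u,u'\in NC'$, consider the family of Step 1 with $w_{\delta/3}=u$, $w_{2\delta/3}=u'$, and no other nonidentity terms in $(0,\delta]$. The left side of \eqref{trace} counts the $H$-fixed elements of $\PP$ with this underlying family. The right side does the same for its translate by $\delta/2$. Translation commutes with $H$, so the two sides agree.

Let $z=\sum_{w\in NC'}w$. For $u\in NC'$, both $uz$ and $zu$ are the sum of all $w\in NC'$ with $w\ge u$. So $z$ is central, and it is fixed by $\sigma$. Since $z-1$ is nilpotent, the binomial series defines $z^t$ for all $t\in\Q$, and its coefficients are polynomials in $t$.

\textbf{Step 3: The count.} Put
\[
F_s=\sum_{w\in S_s\cap NC'}w,\qquad R=\prod_{0<s\le\delta}F_s .
\]
Since $d$ divides $N$, condition (S1) gives $S_{s+\delta}=\sigma(S_s)$. By Step 1, $|\PP(S)^H|=\lambda(R)$.

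Each $S_s$ is stable under conjugation by $c^{h/e}$, because $S_{s+1/e}=S_s$. By the uniqueness in (S2), the factors of an element of $NC'$ again lie in $NC'$. Hence $\prod_{0<s\le1/N}F_s=z$. As $Nh\delta=Ne/d$ is an integer, we get
\[
R\,\sigma(R)\cdots\sigma^{h-1}(R)=\prod_{0<s\le h\delta}F_s=z^{Nh\delta}.
\]
So $R_0=z^{-N\delta}R$ satisfies $R_0\,\sigma(R_0)\cdots\sigma^{h-1}(R_0)=1$. As in the proof of Hilbert's Theorem 90, set
\[
B=\sum_{j=0}^{h-1}R_0\,\sigma(R_0)\cdots\sigma^{j-1}(R_0).
\]
Then $R_0\,\sigma(B)=B$, and $B$ is invertible because its constant term is $h$. Thus $R=Bz^{N\delta}\sigma(B)^{-1}$, and \eqref{trace} gives
\[
|\PP(S)^H|=\lambda\bigl(z^{N\delta}\sigma(B)^{-1}\sigma(B)\bigr)=\lambda(z^{N\delta}).
\]

The right side is a polynomial in $N$ that depends only on $H\le W\times\mu_d$. Whenever $N$ is a positive multiple of $dh$, we may take $S$ to be the Fuss schedule, and Theorem \ref{fuss} shows that the value is $(N+1)^{\dim V^H}$. The polynomial is therefore $(N+1)^{\dim V^H}$.
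\end{proof}

\subsection{Constructing Schedules}

From now on $W$ is real. Given a total order $\prec$ on $T$, call a reduced factorization into reflections \emph{increasing} if its factors increase.

If $t\succ t'$, we may rewrite $tt'$ as $t'\cdot(t'tt')$ or as $(tt't)\cdot t$. It follows that the lexicographically first factorization of $w\in NC$ is increasing, and it begins with the smallest reflection $t\le w$. Symmetrically, some increasing factorization ends with the largest reflection $t\le w$. We call $\prec$ \emph{good} if every $w\in NC$ has only one increasing factorization.

\begin{lemma}\label{order}
Let $\prec$ be good. Let $o:T\to(0,1]$ be weakly increasing, with
\[
o(c^{-1}tc)\equiv o(t)+N/h\pmod 1 .
\]
Then $S_s=\{w\in NC:o(t)\equiv Ns \bmod 1\text{ for all reflections }t\le w\}$ is a $p$-schedule.
\end{lemma}

\begin{proof}
Condition (S1) is clear. By the remarks above, every reflection $t\le w$ lies between the first and last factors of the increasing factorization of $w$. So if we group the factors of this factorization by their values of $o$, each group multiplies to an element of the corresponding $S_s$. This gives a factorization as in (S2). Conversely, any factorization as in (S2) refines to an increasing one, so it is unique.
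\end{proof}

Orders that behave well in rank two were studied in \cite{ABW,MR}. We need the following criterion.

\begin{lemma}\label{ranktwo}
Suppose that $W$ is simply laced and that every $w\in NC$ of length two has only one increasing factorization. Then $\prec$ is good.
\end{lemma}

\begin{proof}
The hypothesis is automatic for a product of two commuting reflections. For a three-cycle $(i\,j\,k)$, it says that
\begin{equation}\label{cyc}
(ij),\ (ik),\ (jk)\ \text{ occur in this cyclic order under }\prec .
\end{equation}

Suppose first that $\ell(w)=3$. If $W_w$ is reducible, an increasing factorization is a shuffle of increasing factorizations in the components, so it is unique. Otherwise we may write $w=(1\,2\,3\,4)$. Let $t$ be the first factor of an increasing factorization. The second factor is the smallest reflection below $tw$, so $t$ precedes every reflection below $tw$. It suffices to show that $t$ is the smallest reflection below $w$. Up to rotating the indices, there are two cases.

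If $t=(12)$, then $t$ precedes $(23)$, $(24)$ and $(34)$. By \eqref{cyc} it also precedes $(13)$ and $(14)$.

If $t=(13)$, then $t$ precedes $(12)$ and $(34)$. By \eqref{cyc}, we have $t\prec(23)\prec(12)$ and $t\prec(14)\prec(34)$. If $(24)\prec t$, then \eqref{cyc} would also give $(34)\prec(23)$ and $(12)\prec(14)$, and these inequalities form a cycle. So $t\prec(24)$.

For general $w$, consider the rule that replaces a decreasing pair of adjacent factors by the increasing factorization of their product. It lowers the factorization lexicographically, so it terminates. It is locally confluent, since moves on disjoint pairs commute and overlapping moves take place inside an element of length three. Any two reduced reflection factorizations of $w$ are connected by Hurwitz moves \cite{Dual}, and hence by this rule and its inverse. By Newman's lemma there is only one terminal factorization.
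\end{proof}

\begin{theorem}\label{exist}
A $p$-schedule exists in each of the following cases:
\begin{enumerate}
\item $W$ is arbitrary and $p\equiv\pm1\pmod h$;
\item $W$ has type $A$, $B$ or $D$, and $p$ is coprime to $h$.
\end{enumerate}
\end{theorem}

\begin{proof}
All Coxeter elements are conjugate, so we may choose $c$ as convenient. The case $p\equiv1$ is the Fuss schedule.

\textbf{Case 1:} $p\equiv-1\pmod h$. Take $c$ bipartite. Steinberg's order on $T$ is good \cite{ABW}. It consists of $h$ consecutive blocks $B_1,\dots,B_h$, one for each line in which reflecting hyperplanes meet the Coxeter plane, and $cB_jc^{-1}=B_{j+2}$ with indices modulo $h$. Put $o(t)=j/h$ for $t\in B_j$. Since $N\equiv-2\pmod h$, Lemma \ref{order} applies.

\textbf{Case 2:} Type $A$. Let $W=\symm_h$ and $c=(1\,2\cdots h)$, and read indices of transpositions modulo $h$. Given real numbers $\varepsilon_i$ with $\varepsilon_{i+h}=\varepsilon_i$, put $\tau_i=-iN/h+\varepsilon_i$. For $i<j<i+h$, define
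\begin{equation}\label{time}
o_\varepsilon(ij)\equiv\max\bigl(\tau_i,\ \tau_j+\lfloor(j-i)p/h\rfloor\bigr)\pmod1,
\end{equation}
with value in $(0,1]$. Coprimality gives $\lfloor rp/h\rfloor+\lfloor(h-r)p/h\rfloor=N$ for $0<r<h$. So replacing $(i,j)$ by $(j,i+h)$ swaps the two entries of the maximum and shifts both by the same integer, and $o_\varepsilon$ is well defined on $T$. The function $o=o_0$ satisfies the congruence in Lemma \ref{order}.

Now take the $\varepsilon_i$ small, negative and generic, so that $\tau_1,\dots,\tau_h$ are distinct modulo $1$. Say that $(ij)$ is \emph{owned} by the endpoint that attains the maximum in \eqref{time}. Order $T$ by $o_\varepsilon$, and order the transpositions owned by $i$ as they appear in the list $(i,i+1),(i,i+2),\dots,(i,i+h-1)$. Then $o$ is weakly increasing. By Lemmas \ref{order} and \ref{ranktwo}, it remains to check \eqref{cyc} for $i<j<k<i+h$.

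Suppose that one vertex owns two of the three transpositions. By cyclic symmetry we may take it to be $i$. Then $(ij)\prec(ik)$, and $(jk)$ is not between them, so \eqref{cyc} holds.

Otherwise each vertex owns exactly one. Put
\[
\alpha=\tau_i,\qquad\beta=\tau_j+\Bigl\lfloor\frac{(j-i)p}h\Bigr\rfloor,\qquad\gamma=\tau_k+\Bigl\lfloor\frac{(j-i)p}h\Bigr\rfloor+\Bigl\lfloor\frac{(k-j)p}h\Bigr\rfloor .
\]
Then $\tau_k+\lfloor(k-i)p/h\rfloor=\gamma+\nu$ with $\nu\in\{0,1\}$. If $j$ owned $(ij)$, we would have $\alpha<\beta<\gamma\le\gamma+\nu<\alpha$, which is absurd. So $i$ owns $(ij)$, $j$ owns $(jk)$ and $k$ owns $(ik)$. That is, $\gamma<\beta<\alpha<\gamma+\nu$, which forces $\nu=1$. Modulo $1$, the values of $o_\varepsilon$ on $(ij),(ik),(jk)$ are $\alpha,\gamma+1,\beta+1$. Since $\alpha<\gamma+1<\beta+1<\alpha+1$, condition \eqref{cyc} holds.

\textbf{Case 3:} Type $B_n$. Here $h=2n$. The poset $NC(B_n)$ is the subposet of $NC(\symm_{2n})$ formed by the elements commuting with $c^n$ \cite{Reiner}. Let $S$ be the schedule of Case 2. Since $N$ is even, $c^{-n}S_sc^n=S_{s+1/2}=S_s$. By the uniqueness in (S2), the factors of an element of $NC(B_n)$ lie in $NC(B_n)$. So the sets $S_s\cap NC(B_n)$ form a schedule.

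\textbf{Case 4:} Type $D_n$. Put $m=n-1$, so that $h=2m$. Index the signed letters $\pm1,\dots,\pm m$ by $\Z/2m$, where $i+m$ is the negative of $i$, and call the remaining two letters $z$ and $\bar z$. Take $c=(1\,2\cdots2m)(z\,\bar z)$. We write each signed permutation by listing one cycle from each pair of opposite cycles. The reflections are then $(ij)$ with $j\ne i,i+m$, together with $(iz)$ and $(i\bar z)$. The elements of $NC$ of type $A_2$ are the cycles $(i\,j\,k)$ with $i<j<k<i+m$, and the cycles $(i\,j\,z)$ and $(i\,j\,\bar z)$ with $i<j<i+m$ \cite{AR}.

Proceed as in Case 2, with $\varepsilon_{i+m}=\varepsilon_i$. Since $N$ is even, $\tau_{i+m}\equiv\tau_i\pmod 1$, and \eqref{time} is well defined on the reflections $(ij)$. Let $i$ own $(iz)$ and $(i\bar z)$, and give both the value $\tau_i$ modulo $1$. For $1\le i\le m$, order the reflections owned by $i$ as they appear in the list
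\[
(i,i+1),\dots,(i,i+m-1),\ (iz),\ (i\bar z),\ (i,i+m+1),\dots,(i,i+2m-1).
\]
The cycles $(i\,j\,k)$ are handled as in Case 2. For $(i\,j\,z)$, either $i$ owns $(ij)$ and $(ij)\prec(iz)$, or $j$ owns $(ij)$ and $(jz)\prec(ij)$. In both cases the third reflection has a different owner, so \eqref{cyc} holds. The same argument applies to $\bar z$.
\end{proof}

In types $I_2(m)$ and $H_3$, every admissible $p$ is congruent to $\pm1$ modulo $h$, so these types are covered completely.

\begin{example}
Let $W=\symm_4$ and $p=3$. Formula \eqref{time} gives $o=1/2$ on $(12),(34),(13)$ and $o=1$ on the other transpositions. The only nontrivial position in $(0,1/4]$ is $1/4$, so $NC(\symm_4,3)$ is identified with
\[
S_{1/4}=\{1,\ (12),\ (34),\ (13),\ (12)(34)\}.
\]
Rotation is conjugation by $c^2$. It has three fixed points, and $[5]_q[6]_q/[2]_q[3]_q$ takes the value $3$ at $q=-1$.
\end{example}

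\section{Cyclic Sieving}

Let $\mu_N$ act on a finite set $Y$. A polynomial $Y(q)$ gives an instance of the \emph{cyclic sieving phenomenon} \cite{RSW} if each $\zeta\in\mu_N$ has exactly $Y(\zeta)$ fixed points. Throughout this section, $p$ is admissible and $\Theta$ is the map of Proposition \ref{cherednik}. By Theorem \ref{schedule}, the results apply equally to the factorizations allowed by any $p$-schedule, where the type of a factorization is $V^{\pi_0}$.

\begin{theorem}\label{catalan}
Rotation on $NC(W,p)$ exhibits the cyclic sieving phenomenon with
\[
\Cat_q(W,p)=\prod_{i=1}^n\frac{[p+d_i-1]_q}{[d_i]_q}.
\]
\end{theorem}

\begin{proof}
We argue as in \cite{ARR}. Filter the ring of functions on $V^\Theta$ by degree. The associated graded ring is a quotient of $\C[V]/(\Theta)$, and both have dimension $p^n$, so they are equal. The filtration is stable under $W\times\mu_N$. Taking $W$-invariants, we see that the number of points of $NC(W,p)$ fixed by $\zeta^{-1}$, and hence by $\zeta$, is the Hilbert series of $(\C[V]/(\Theta))^W$ evaluated at $\zeta$. By the Koszul resolution and Solomon's formula \cite{Solomon}, this series is
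\[
\frac1{|W|}\sum_{w\in W}\frac{\det(1-q^pw)}{\det(1-qw)}=\Cat_q(W,p).\qedhere
\]
\end{proof}

To refine this by type, let $X$ be a flat of dimension $r\ge1$. Let $\Gamma$ be the group of transformations of $X$ induced by its setwise stabilizer in $W$. The polynomial vector fields on $X$ that are tangent to all hyperplanes of the restricted arrangement form a free $\C[X]$-module \cite{OT}. Choose a graded $\Gamma$-stable space $M=\bigoplus_bM_b$ of free generators. It has a homogeneous basis $\xi_1,\dots,\xi_r$ in which $\xi_1$ is the Euler field. Let $b_1=1,b_2,\dots,b_r$ be the degrees of these fields. By Terao's factorization theorem, the restricted arrangement has characteristic polynomial $\prod_i(t-b_i)$. Define
\[
\Krew_q(W,p,X)=\frac1{|\Gamma|}\sum_{w\in\Gamma}\frac{\prod_b\det(1-q^{p-b}w\mid M_b)}{\det(1-qw\mid X)} .
\]

\begin{theorem}\label{kreweras}
The function $\Krew_q(W,p,X)$ is a polynomial with nonnegative integer coefficients. With this polynomial, rotation on the elements of $NC(W,p)$ of type $X$ exhibits the cyclic sieving phenomenon.
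\end{theorem}

\begin{proof}
Let $X^\circ$ be the complement of the restricted arrangement, and put $Z=V^\Theta\cap X^\circ$. The elements of type $X$ form the set $Z/\Gamma$. Each flat $Y$ contains $p^{\dim Y}$ points of $V^\Theta$, so M\"obius inversion gives $|Z|=\prod_i(p-b_i)$.

The map $\Theta$ preserves every flat. Hence $\Theta|_X=\sum_ig_i\xi_i$, where $g_i$ is homogeneous of degree $p-b_i$. The $g_i$ are the coordinates of a $\Gamma$-equivariant map $X\to M$, and they have no common zero other than the origin. The $\xi_i$ are linearly independent at each point of $X^\circ$. So $Z$ is the set of solutions in $X^\circ$ of
\begin{equation}\label{geqs}
g_1=1,\qquad g_2=\dots=g_r=0 .
\end{equation}
The function $\Krew_q(W,p,X)$ is the graded Euler characteristic of the $\Gamma$-invariant part of the Koszul complex on $g_1,\dots,g_r$.

If some $g_i$ is a nonzero constant, then $i\ne1$, the set $Z$ is empty, and the Koszul complex is exact. The theorem holds in this case.

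Otherwise all the $g_i$ vanish at the origin and have no other common zero, so they form a regular sequence. Then $\Krew_q(W,p,X)$ is the Hilbert series of $(\C[X]/(g_1,\dots,g_r))^\Gamma$. By \eqref{geqs}, the associated graded ring of the functions on $Z$ is a quotient of $\C[X]/(g_1,\dots,g_r)$. Both have dimension $\prod_i(p-b_i)$, so they are equal. We conclude as in Theorem \ref{catalan}.
\end{proof}

Suppose that $W=\symm_a$, that $p=b$, and that $X$ has $r_i$ blocks of size $i$ and $k$ blocks in all. Then $M$ is a trivial $\Gamma$-module with degrees $1,\dots,k-1$, and $\Gamma=\prod_i\symm_{r_i}$. Molien's formula gives
\[
\Krew_q(\symm_a,b,X)=\frac{[b-1]!_q}{[r_1]!_q\cdots[r_a]!_q\,[b-k]!_q},
\]
which is the polynomial of \cite{Bodnar}.

For $p=kh+1$, Theorem \ref{catalan} was proved case by case in \cite{BessisReiner,KM}. At those parameters Reiner and Sommers \cite{RS} proved Kreweras sieving in the classical types, with polynomials defined through Springer theory. We do not compare their polynomials with ours. For $p\equiv-1\pmod h$, the closest earlier results are those of Krattenthaler and Stump \cite{KS} on cyclic actions on positive Fuss noncrossing partitions.

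\section{Parking Functions}

For $w\in W$, let $\mult_w(\zeta)$ be the multiplicity of $\zeta$ as an eigenvalue of $w$ on $V$.

\begin{theorem}\label{main}
Let $W$ be an irreducible real reflection group, and let $p$ be admissible.
\begin{enumerate}
\item The character of $W\times\mu_{p-1}$ on $\Park(W,p)$ is $\chi(w,\zeta)=p^{\mult_w(\zeta)}$.
\item The reduced hsops of degree $p$ form a nonempty Zariski open set, and $V^\Theta\cong\Park(W,p)$ for each of them.
\item For every $p$-schedule $S$, we have $\PP(S)\cong\Park(W,p)$. In particular, $\Park^{NC}_W(k)\cong\Park(W,kh+1)$.
\item For coprime $a$ and $b$, the set $\Park(\symm_a,b)$ is isomorphic to Bodnar's $\Park^{NC}(a,b)$.
\end{enumerate}
All of these isomorphisms are $W\times\mu_{p-1}$-equivariant. Moreover, for every irreducible well-generated complex reflection group and every $k\ge1$, the reduced hsops of degree $kh+1$ form a nonempty Zariski open set, and $V^\Theta\cong\Park^{NC}_W(k)$ for each of them.
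\end{theorem}

\begin{proof}
By Lemma \ref{marks}, Proposition \ref{cherednik}, and Theorems \ref{fuss} and \ref{schedule}, the sets in (2), in (3) and in the last sentence are parking sets, and the open sets are nonempty. Parking sets with the same parameter are isomorphic. For (1), take $H=\langle(w,\zeta)\rangle$. Then $\dim V^H=\mult_w(\zeta^{-1})$, which equals $\mult_w(\zeta)$ because $W$ is real. For (4), Bodnar \cite[Section 7]{Bodnar} shows that $\Park^{NC}(a,b)\cong V^\Theta$ for every reduced $\Theta$, so (2) applies.
\end{proof}

The last sentence of Theorem \ref{main} is the Generic Strong Conjecture, and it implies the Intermediate and Weak Conjectures. The Strong Conjecture asserts in addition that every hsop of degree $kh+1$ is reduced. The next result shows that the word ``generic'' cannot be removed.

\begin{theorem}\label{false}
Let $W$ have type $B_n$ with $n\ge2$, let $m\ge3$, and put $Q=x_1^2+\dots+x_n^2$. Then
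\[
\Theta(x)_i=x_i\bigl(x_i^{2m}-Q^{m-1}x_i^2-Q^m\bigr)
\]
is an hsop of degree $2m+1$ that is not reduced. In particular, the Strong Conjecture fails for $B_n$ and the Fuss parameter $k$ whenever $n\ge 2$ and $kn\ge3$.
\end{theorem}

\begin{proof}
The map is equivariant and homogeneous. Suppose that $\Theta(x)=0$. If $Q(x)=0$, then $x=0$. Otherwise we may scale $x$ so that $Q(x)=1$. Then each nonzero $x_i^2$ is a root of $y^m-y-1$. This polynomial is irreducible over $\Q$ \cite{Selmer}, and its roots sum to zero because $m\ge3$. Averaging the equation $\sum_ix_i^2=1$ over the Galois group gives $0=1$. Hence $\Theta$ is an hsop.

Now let $x=(\lambda,0,\dots,0)$ with $\lambda^{2m}=-1$. Then $\Theta(x)=x$. At this point $\partial\Theta_2/\partial x_2=-Q^m=1$, and the other partial derivatives of $\Theta_2$ vanish. So the second row of $D\Theta(x)-1$ is zero, and $V^\Theta$ has fewer than $(2m+1)^n$ points. For the last sentence, take $m=kn$.
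\end{proof}

The degenerate point in this proof lies on a one-dimensional flat. So the assertion in \cite[Section 2.6]{ARR} that such points have multiplicity one holds inside the flat, but not in general in $V$.

\section{Future Work}

The remaining problem is to describe $NC(W,p)$ by factorizations in the following cases.
\[
\begin{array}{c|c|l}
W&h&p\bmod h\\\hline
F_4,\ E_6&12&5,7\\
E_7&18&5,7,11,13\\
H_4&30&11,19\\
E_8&30&7,11,13,17,19,23
\end{array}
\]
Theorems \ref{catalan}, \ref{kreweras} and \ref{main} hold in all of them. After positions are rescaled by $N$, the definition of a schedule depends only on $p$ modulo $h$. So the existence of a schedule is a finite question for each entry of the table, and by Theorem \ref{schedule} a positive answer would settle that entry.

We do not expect the answer to be positive in every case. A hand computation with noncrossing elements of length two, which we do not reproduce and do not claim as a theorem, suggests that $E_8$ has no schedule when $p\equiv17\pmod{30}$. A uniform description may therefore need a rule in which the elements allowed at one position depend on those at nearby positions.

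\begin{thebibliography}{99}

\bibitem{Armstrong} D. Armstrong, \emph{Generalized noncrossing partitions and combinatorics of Coxeter groups}, Mem. Amer. Math. Soc. 202 (2009).

\bibitem{ARR} D. Armstrong, V. Reiner and B. Rhoades, \emph{Parking spaces}, Adv. Math. 269 (2015), 647--706.

\bibitem{ARW} D. Armstrong, B. Rhoades and N. Williams, \emph{Rational associahedra and noncrossing partitions}, Electron. J. Combin. 20 (2013).

\bibitem{ABW} C. Athanasiadis, T. Brady and C. Watt, \emph{Shellability of noncrossing partition lattices}, Proc. Amer. Math. Soc. 135 (2007), 939--949.

\bibitem{AR} C. Athanasiadis and V. Reiner, \emph{Noncrossing partitions for the group $D_n$}, SIAM J. Discrete Math. 18 (2004), 397--417.

\bibitem{Dual} D. Bessis, \emph{The dual braid monoid}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003), 647--683.

\bibitem{Bessis} D. Bessis, \emph{Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. 181 (2015), 809--904.

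\bibitem{BessisReiner} D. Bessis and V. Reiner, \emph{Cyclic sieving of noncrossing partitions for complex reflection groups}, Ann. Comb. 15 (2011), 197--222.

\bibitem{Bodnar} M. Bodnar, \emph{Rational noncrossing partitions for all coprime pairs}, arXiv:1701.07198.

\bibitem{BR} M. Bodnar and B. Rhoades, \emph{Cyclic sieving and rational Catalan theory}, arXiv:1510.08502.

\bibitem{DW} C. Defant and N. Williams, \emph{Noncrossing combinatorics, the full twist, and decategorification of knot invariants}, arXiv:2608.06225.

\bibitem{Prelim} T. Douvropoulos, \emph{Parking space conjectures}, report, University of Minnesota.

\bibitem{Dou} T. Douvropoulos, \emph{Lyashko--Looijenga morphisms and primitive factorizations of Coxeter elements}, arXiv:1808.10395.

\bibitem{DJV} T. Douvropoulos and M. Josuat-Verg\`es, \emph{The generalized cluster complex: refined face counts and related parking spaces}, SIGMA 19 (2023).

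\bibitem{DJO} C. Dunkl, M. de Jeu and E. Opdam, \emph{Singular polynomials for finite reflection groups}, Trans. Amer. Math. Soc. 346 (1994), 237--256.

\bibitem{FS} M. Feigin and A. Silantyev, \emph{Singular polynomials from orbit spaces}, Compos. Math. 148 (2012), 1867--1879.

\bibitem{GLTW} P. Galashin, T. Lam, M.-T. Trinh and N. Williams, \emph{Rational noncrossing Coxeter--Catalan combinatorics}, arXiv:2208.00121.

\bibitem{GG} I. Gordon and S. Griffeth, \emph{Catalan numbers for complex reflection groups}, Amer. J. Math. 134 (2012), 1491--1502.

\bibitem{Haiman} M. Haiman, \emph{Conjectures on the quotient ring by diagonal invariants}, J. Algebraic Combin. 3 (1994), 17--76.

\bibitem{KM} C. Krattenthaler and T. M\"uller, \emph{Cyclic sieving for generalised non-crossing partitions associated to complex reflection groups of exceptional type}, arXiv:1001.0028.

\bibitem{KS} C. Krattenthaler and C. Stump, \emph{Positive $m$-divisible non-crossing partitions and their Kreweras maps}, arXiv:2506.14996.

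\bibitem{MR} H. M\"uhle and V. Ripoll, \emph{Connectivity properties of factorization posets in generated groups}, Order 37 (2020).

\bibitem{OT} P. Orlik and H. Terao, \emph{Coxeter arrangements are hereditarily free}, T\^ohoku Math. J. 45 (1993), 369--383.

\bibitem{Reiner} V. Reiner, \emph{Non-crossing partitions for classical reflection groups}, Discrete Math. 177 (1997), 195--222.

\bibitem{RS} V. Reiner and E. Sommers, \emph{Weyl group $q$-Kreweras numbers and cyclic sieving}, arXiv:1605.09172.

\bibitem{RSW} V. Reiner, D. Stanton and D. White, \emph{The cyclic sieving phenomenon}, J. Combin. Theory Ser. A 108 (2004), 17--50.

\bibitem{Fuss} B. Rhoades, \emph{Parking structures: Fuss analogs}, arXiv:1205.4293.

\bibitem{Evidence} B. Rhoades, \emph{Evidence for parking conjectures}, arXiv:1504.06869.

\bibitem{Selmer} E. Selmer, \emph{On the irreducibility of certain trinomials}, Math. Scand. 4 (1956), 287--302.

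\bibitem{Solomon} L. Solomon, \emph{Invariants of finite reflection groups}, Nagoya Math. J. 22 (1963), 57--64.

\bibitem{Stack} J. Stack, \emph{Parking spaces for complex reflection groups}, arXiv:2502.01970.

\bibitem{SW} J. Stack and N. Williams, \emph{Posh parking spaces}, arXiv:2610.07280.

\end{thebibliography}

\end{document}
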